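# Semisimplicity of Frobenius on Local Shimura Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Frobenius, corrected by the central element attached to the Newton point, acts semisimply on the compactly supported $\ell$-adic cohomology of every moduli space of local shtukas. Its eigenvalues are roots of unity times rational powers of $q$. The group, isocrystal, coweight and level are arbitrary, and no form of the local Langlands conjecture is assumed. The proof uses the theory of Fargues–Scholze to write the logarithm of Frobenius as a commutator. As applications, we obtain Frobenius semisimplicity for the isotypic parts of this cohomology and for the tubes over basic loci of Shimura varieties.

## Notation

1. $E$ is a non-archimedean local field with uniformizer $\varpi$, residue field $\mathbb F_q$ of characteristic $p$, and Weil group $W$.
2. $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\ne p$, and we fix $\sqrt q\in\Lambda$. We write $\Sigma\subset\Lambda^\times$ for the group of elements having a positive power in $q^{\mathbb Z}$.
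3. $\operatorname{Rep}W$ is the category of finite-dimensional continuous $\Lambda$-representations of $W$.
4. $G/E$ is quasi-split connected reductive, with maximal torus and Borel $T\subset B$ and cocenter $G^{\rm ab}$. We write ${}^LG=\hat G\rtimes Q$ with $Q$ a finite Galois group, and $\hat{\mathfrak t}=X^*(T)\otimes\Lambda\subset\hat{\mathfrak g}$ for the dual Lie algebras.
5. $X=\mathrm{Div}^1$, and $\Lambda(1)$ is the cyclotomic character viewed as a sheaf on $X$.
6. For $b\in B(G)$, $i_b$ is the inclusion of the corresponding stratum of $\mathrm{Bun}_G$, and $J_b$ is the $\sigma$-centralizer.
7. $\nu_b$ is the slope cocharacter of the bundle $\mathcal E_b$, normalized so that $\mathcal O(1)$ has slope $1$. Fix $s\geq 1$ such that every $s\nu_b$ is integral, and put $\varpi_b=(s\nu_b)(\varpi)$. This is a central element of $J_b(E)$.
8. $D(-)$ is the six-functor formalism with $\Lambda$-coefficients obtained by base change from motivic sheaves; see [Sch], [HHS, Notation] and [TL]. It satisfies excision, and on $\mathrm{Bun}_G$ it recovers $D_{\rm lis}$ of [FS].
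9. For $\mathbb G_m$, the standard Hecke operator raises degrees by one and sends a character $\chi$ to $\chi\boxtimes(\chi\circ\mathrm{rec})$. This fixes the sign of the reciprocity map. We write $\deg w$ for the valuation of $\mathrm{rec}(w)$.

## 1. Introduction

Fix $b\in B(G)$ and a dominant cocharacter $\mu$ with reflex field $E_\mu$. These data define a tower of moduli spaces of local shtukas $\mathrm{Sht}(G,b,\mu)_K$, indexed by compact open subgroups $K\subset G(E)$ [SW]. For minuscule $\mu$ they are the local Shimura varieties of [RV]. Their geometric cohomology with coefficients in the Satake sheaf,
$$H^i_c(G,b,\mu)_K:=H^i_c(\mathrm{Sht}(G,b,\mu)_K,\mathcal S_\mu),$$
carries commuting actions of $J_b(E)$ and $W_{E_\mu}$. One can pass to the limit over $K$ and take the derived tensor product with an irreducible representation $\pi$ of $G(E)$ or $\rho$ of $J_b(E)$. This gives the isotypic complexes $R\Gamma_c(G,b,\mu)[\pi]$ and $R\Gamma_c(G,b,\mu)[\rho]$, whose cohomology has finite length [FS, IX.3].

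One would like to know these groups as Galois modules. The Kottwitz conjecture [RV] predicts only their class in a Grothendieck group, and its general form in [HKW] forgets the Weil group. The duality theorem of [Ham1] relates the groups to one another without determining them. For non-supercuspidal parameters, which are the subject of [Ham1], eigenvalues of Frobenius can collide, and it is not clear that Frobenius is semisimple. This is the local counterpart of the semisimplicity conjecture of Grothendieck, Serre and Tate.

A correction is needed at finite level, since already for $\mathbb G_m$ Frobenius permutes infinitely many components freely. The right correction is the one used in [RZ] to make the Weil descent datum effective. Our main theorem is the following.

**Theorem 1.1.** *For any $(G,b,\mu)$, $K$ and $i$, and any $w\in W_{E_\mu}$ with $\deg w\neq0$, the operator*
$$w^s\,\varpi_b^{-\deg w}$$
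*is diagonalizable on $H^i_c(G,b,\mu)_K$. It has finitely many eigenvalues, and they lie in $\Sigma$.*

If $G$ is semisimple and $b$ is basic, then $\varpi_b=1$, and the conclusion holds for $w$ itself. The assumption that $G$ is quasi-split is removed in Corollary 3.2. On isotypic parts no correction is needed.

**Theorem 1.2.** *Let $w\in W_{E_\mu}$ with $\deg w\ne0$.*

1. *For any $b$ and any irreducible $\rho$, $w$ acts semisimply on $H^i(R\Gamma_c(G,b,\mu)[\rho])$.*
2. *For basic $b$ and any irreducible $\pi$, $w$ acts semisimply on $H^i(R\Gamma_c(G,b,\mu)[\pi])$.*

*If the central character of $\rho$, respectively $\pi$, has finite order, then the eigenvalues lie in $\Sigma$.*

We explain the idea of the proof. Let $L$ be the logarithm of the unipotent part of Frobenius. It commutes with $W$ and is additive in tensor products. On Hecke operators it therefore behaves like an element of $\hat{\mathfrak g}$, and it defines a map $u:\mathcal F\to T_{\hat{\mathfrak g}}\mathcal F$ for sheaves $\mathcal F$ of finite length on $\mathrm{Bun}_G$. A Chern class on the Hecke stack gives a map in the other direction, $\xi:T_{\hat{\mathfrak g}}\mathcal F\to\mathcal F(1)[2]$. Local Tate duality, in the form $H^2(W,\Lambda(1))=\Lambda$, turns $\xi\circ u$ into an endomorphism $z_{\mathcal F}$ of $\mathcal F$.

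The map $\xi$ commutes with a second Hecke operator $T_V$ except where the two legs meet. There the defect is the action of $\hat{\mathfrak g}$ on $V$. This gives
$$z_{T_V\mathcal F}-T_V(z_{\mathcal F})=L .$$
It remains to compute $z$ on each stratum. Eisenstein series reduce this to supercuspidal representations, where $z$ is essentially the logarithm of $\varpi_b$. The same argument, applied to logarithms of the semisimple part of Frobenius, controls the eigenvalues.

**Remark 1.1.**

1. For the Lubin–Tate and Drinfeld towers, and for period domains, the Galois action is known explicitly [Dat1], [Orl]. In general, Mieda [Mie] bounds the weights of the cohomology of rigid spaces, and Koshikawa [Kos] gives Eichler–Shimura polynomials annihilating Frobenius. These polynomials can have repeated roots, so they do not give semisimplicity. The categorical local Langlands conjecture would describe the cohomology completely, but in [HM] it is conditional even for $\mathrm{GL}_n$.
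2. The map $\xi$ is a form of the degree two generator of the derived Satake category [BF], [Ban]. Dat [Dat2] studied the corresponding Lefschetz operator on the Lubin–Tate tower. Commutation relations between tautological classes and Hecke operators, supported on the diagonal, appear for algebraic curves in [HMMS], [KO], [LW] and [Wan]. Proposition 2.4 is an analogue for the Fargues–Fontaine curve, and its interpretation as an Atiyah class is in the spirit of [Ber]. The filtration in Proposition 2.6 goes back to [BG]; see [Ham2, Theorem 6.1] for the Borel case here. To our knowledge, the operator $z$ and its use for semisimplicity are new.
3. We do not prove semisimplicity on the whole cohomology of a global Shimura variety. There one would also have to control the action of $\varpi_b$ on the cohomology of non-basic Igusa varieties.

Section 2 constructs $z$ and proves Theorem 1.1. Section 3 gives the applications.

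## 2. Proof of the Main Theorem

### 2.1. Recollections

For a finite set $I$, let $\mathcal H^I=\mathcal H_G^I$ be the stack of modifications $\mathcal E_0\dashrightarrow\mathcal E_1$ with legs in $X^I$. It has maps $h_0$ to $\mathrm{Bun}_G$ and $h_1$ to $\mathrm{Bun}_G\times X^I$. A *kernel* is a sheaf $\mathcal K$ on $\mathcal H^I$ with bounded support. It defines a functor $T_{\mathcal K}=h_{1!}(h_0^*(-)\otimes\mathcal K)$, and convolution of kernels corresponds to composition of functors. We use the following standard facts from [FS], adapted to our sheaf theory in [Sch] and [HHS].

**(A) The curve.** The space $X$ is proper and cohomologically smooth, and $D^b(\operatorname{Rep}W)$ embeds fully faithfully in $D(X)$. In degrees $0,1,2$, the groups $H^*(X,\Lambda)$ have dimensions $1,1,0$, and the groups $H^*(X,\Lambda(1))$ have dimensions $0,1,1$.

A point $x$ of $X$ is a divisor on the Fargues–Fontaine curve. The restriction $\mathcal V|_x$ of a vector bundle to this divisor has Chern classes in $H^{2i}(-,\Lambda(i))$. *Below, the twist $(1)$ is always taken along the leg called $x$.*

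On $X^2$, with coordinates $(x,y)$, the line bundle $\mathcal O(y)|_x$ is trivialized off the diagonal $\Delta$. Its refined Chern class gives the purity isomorphism $\Lambda\cong\Delta^!\Lambda(1)[2]$, hence a class $[\Delta]$ and a trace map $\int$. We have $\int c_1(\mathcal L|_x)=\deg\mathcal L$. Poincaré duality gives
$$[\Delta]=\eta_2\otimes1+\eta_1\otimes\delta,\qquad \Delta^*[\Delta]=0. \tag{1}$$
Here $\eta_i$ is a basis of $H^i(X,\Lambda(1))$ with $\int\eta_2=1$, and $\delta$ is a basis of $H^1(X,\Lambda)$. The second identity holds because $\int\Delta^*[\Delta]$ is the Euler characteristic of $X$, which is zero.

**(B) Satake sheaves** [FS, VI.7, VI.9, VI.11]. A representation $V$ of $({}^LG)^I$ gives a kernel $\mathcal S_V$, which is ULA over $X^I$. We write $T_V$ for its functor. Merging legs corresponds to restricting $V$ along a diagonal, and $\mathcal S_{V\boxtimes V'}$ is the convolution of $\mathcal S_V$ and $\mathcal S_{V'}$ in either order. Over each connected component of $\mathrm{Bun}_G$, a morphism $\mathcal S_V\to\mathcal S_{V'}$ comes from a unique map of representations.

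**(C) Constant terms** [FS, VI.3, VI.9, IX.7]. Let $P$ be a parabolic with Levi quotient $M$. Over a geometric point, a $P$-structure on either bundle of a modification induces one on the other. Accordingly, $\mathcal H_G^I\times_{\mathrm{Bun}_G}\mathrm{Bun}_P$ is stratified by pieces $\mathcal H_P^{I,d}$ of $\mathcal H_P^I$. The integer $d$ is the change in degree of the line bundle attached to the determinant of the unipotent radical.

Let $\mathrm{CT}^d(\mathcal K)$ be the $!$-pushforward of $\mathcal K|_{\mathcal H_P^{I,d}}$ to $\mathcal H^I_M\times_{\mathrm{Bun}_M}\mathrm{Bun}_P$, the fibre product being taken over $\mathcal E_1$. Put $\mathrm{CT}=\bigoplus_d\mathrm{CT}^d$, and let $V=\bigoplus V_d$ be the corresponding grading of $V$ as a representation of $({}^LM)^I$.

Then $\mathrm{CT}^d(\mathcal S_V)$ is the pullback of $\mathcal S^M_{V_d}$, up to a shift and half-integral Tate twists along the legs. This is natural in $V$ and compatible with fusion. For $d=0$ there is no shift, and for $d=0$ with one leg there is no twist.

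**(D) Finite sheaves** [FS, VII.7, IX.2]. Let $\mathcal D\subset D(\mathrm{Bun}_G)$ consist of the objects that are compact and ULA. Equivalently, they are supported on finitely many strata and their stalks have total cohomology of finite length. Morphism spaces in $\mathcal D$ are finite-dimensional. By (A) and the Künneth formula,
$$\mathcal D_J:=\mathcal D\otimes D^b(\operatorname{Rep}W)^{\otimes J}$$
is a full subcategory of $D(\mathrm{Bun}_G\times X^J)$. Hecke operators preserve compact and ULA objects and take values in $W^I$-equivariant objects. Hence $T_V$ maps $\mathcal D_J$ to $\mathcal D_{J\sqcup I}$. Forgetting the Weil group actions gives the *underlying object*, which lies in $\mathcal D$.

**(E) Eisenstein series** [HHS, Theorem 1.2.1 and §2]. For the maps $\mathrm{Bun}_M\xleftarrow{\mathfrak q}\mathrm{Bun}_P\xrightarrow{\mathfrak p}\mathrm{Bun}_G$, the functor $\mathrm{Eis}=\mathfrak p_!\mathfrak q^*$ preserves finite sheaves. Let $b_M\in B(M)$ be basic with image $b\in B(G)$.

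- If $P$ is the Harder–Narasimhan parabolic of $\mathcal E_b$, then $J_{b_M}=J_b$ and $\mathrm{Eis}(i_{b_M!}A)=i_{b!}A$. Every $b$ arises in this way.
- If $\nu_{b_M}$ is central in $G$, then $\mathrm{Eis}(i_{b_M!}A)=i_{b!}\mathrm{Ind}\,A$. The induction is unnormalized, from a parabolic of $J_b$ with Levi $J_{b_M}$. For basic $b$, every parabolic of $J_b$ arises in this way.

We also need a Gysin construction. Let $\mathcal K,\mathcal K'$ be sheaves on a stack over $X^2$. For $f:\Delta^*\mathcal K\to\Delta^*\mathcal K'$, let $\gamma(f)$ be the composite
$$\mathcal K\to\Delta_*\Delta^*\mathcal K\xrightarrow{f}\Delta_*\Delta^*\mathcal K'=\mathcal K'\otimes\Delta_*\Lambda\to\mathcal K'(1)[2].$$
This is natural in $\mathcal K$ and $\mathcal K'$. It commutes with pullback, tensor product and $!$-pushforward over $X^2$. If $f=\Delta^*\tilde f$, then $\gamma(f)=[\Delta]\cup\tilde f$.

**Lemma 2.1.** *Suppose $\mathcal K'$ is ULA over $X^2$. If two maps $\mathcal K\to\mathcal K'(1)[2]$ agree off the diagonal, then their difference is of the form $\gamma(f)$, and they have the same restriction to the diagonal.*

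*Proof.* By excision, the difference factors through $\Delta_*\Delta^!\mathcal K'(1)[2]$. This equals $\Delta_*\Delta^*\mathcal K'$ because $\mathcal K'$ is ULA, which gives $f$. Then $\Delta^*\gamma(f)=\Delta^*[\Delta]\cup f=0$ by (1). $\square$

### 2.2. Logarithms of Frobenius

Let $g=g_sg_u$ be the Jordan decomposition of a unit in a finite-dimensional $\Lambda$-algebra.

**Definition 2.1.** A *logarithm* is one of the following rules.

- Type (u): $\operatorname{Log}g=\log g_u$.
- Type (s): $\operatorname{Log}g=\lambda(g_s)$, where $\lambda:\Lambda^\times\to\mathbb Q$ is a homomorphism with $\lambda(q)=0$, applied to the eigenvalues.

Logarithms are additive on commuting elements. An element is killed by all logarithms exactly when it is semisimple with eigenvalues in $\Sigma$. Fix a logarithm.

For $\tau\in\operatorname{Rep}W$ and $\deg w\neq0$, put $L=\operatorname{Log}\tau(w)/\deg w$. This operator is independent of $w$ and commutes with $W$. To see this, let $(\tau_0,N)$ be the associated Weil–Deligne representation. A power of $\tau_0(w)$ is central in $\tau_0(W)$, and $\tau_0(w)$ scales $N$ by a power of $q$. So $\operatorname{Log}\tau_0(w)/\deg w$ is independent of $w$ and commutes with $\tau_0(W)$ and $N$. Finally, $\tau(w)$ is conjugate to $\tau_0(w)$ by some $\exp(tN)$.

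Thus $L$ is an endomorphism of the identity functor of $\operatorname{Rep}W$. It is additive in tensor products and zero on half-integral Tate twists. For each $j\in J$ it induces an endomorphism $L_j$ of the identity functor of the stable $\infty$-category $\mathcal D_J$. Merging legs $j$ and $j'$ turns $L_j+L_{j'}$ into the operator of the merged leg.

For $V\in\operatorname{Rep}{}^LG$, let $\iota_V:\hat{\mathfrak g}\to V\otimes V^*$ be the action map. For $\mathcal F\in\mathcal D_J$, define
$$e_V:\ \mathcal F\xrightarrow{\rm coev}T_{V\otimes V^*}\mathcal F\xrightarrow{\Delta^*L_1}T_{V\otimes V^*}\mathcal F,$$
where $L_1$ acts on $T_{V\boxtimes V^*}\mathcal F$ along the leg carrying $V$. Set
$$\mathfrak g_1=[\hat{\mathfrak g},\hat{\mathfrak g}],\qquad \mathfrak g_2=\operatorname{Lie}Z(\hat G)^Q,\qquad\mathfrak g=\mathfrak g_1\oplus\mathfrak g_2 .$$
Fix a faithful representation $V_0$ of ${}^LG$ and an equivariant retraction $\mathrm{pr}$ of $\iota_{V_0}$.

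**Lemma 2.2.** *The natural map $u=\mathrm{pr}\circ e_{V_0}:\mathcal F\to T_{\hat{\mathfrak g}}\mathcal F$ has the following properties.*

1. *$e_V=\iota_V\circ u$ for every $V$.*
2. *$u$ factors through $T_{\mathfrak g}\mathcal F$. We write $u=u_1+u_2$ accordingly.*
3. *$u_{T_V\mathcal F}=T_V(u_{\mathcal F})$ as maps to $T_{\hat{\mathfrak g}\boxtimes V}\mathcal F$. After merging the two legs, the composite of this map with $\mathrm{act}:\hat{\mathfrak g}\otimes V\to V$ is the operator $L$ on $T_V\mathcal F$.*

*Proof.* The category $\operatorname{Rep}{}^LG$ is semisimple. So the functor $V\mapsto\operatorname{Hom}(\mathcal F,T_V\mathcal F)$ has the form $(R\otimes V)^{{}^LG}$ for some representation $R$. The maps $e_V$ are natural in $V$, so they assemble into an equivariant linear map $e:\mathcal O({}^LG)\to R$. Additivity of $L$ under merging of legs gives
$$e_{V\otimes V'}=e_V\otimes\mathrm{coev}_{V'}+\mathrm{coev}_V\otimes e_{V'},$$
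that is, $e(ff')=e(f)f'(1)+f(1)e(f')$. Hence $e$ factors through the cotangent space $\hat{\mathfrak g}^*$ at the identity. This proves (1).

The complement of $\mathfrak g$ in $\hat{\mathfrak g}$ is a representation of $Q$ without invariants. It has no $W$-cohomology, so (2) follows from the Künneth formula.

For (3), both maps are obtained from $L_1$ on $T_{V_0\boxtimes V_0^*\boxtimes V}\mathcal F$. We have $\mathrm{act}=(1\otimes\mathrm{ev})(\iota_V\otimes1)$, so by (1) the composite is $(1\otimes\mathrm{ev})\circ L_1\circ(\mathrm{coev}\otimes1)$. The map $1\otimes\mathrm{ev}$ is defined as soon as the second and third legs are merged, so it commutes with $L_1$. The zigzag identity finishes the proof. $\square$

### 2.3. The Chern class

Fix a faithful representation $U$ of $G$ over $E$. For Levi subgroups we always use the restrictions of $U$ and $V_0$.

Consider $\mathcal H^{\{x\}}\times X$, with second coordinate $x'$. The bundles $\mathcal E_0^U|_{x'}$ and $\mathcal E_1^U|_{x'}$ are identified where $x'\ne x$. Hence
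$$\mathrm{ch}_2(\mathcal E_1^U|_{x'})-\mathrm{ch}_2(\mathcal E_0^U|_{x'})$$
has a canonical lift to cohomology with supports in $\{x'=x\}$. By purity, this lift is a class
$$c\in H^2(\mathcal H^{\{x\}},\Lambda(1)).$$
It plays the role of the first Chern class of the determinant line bundle, and has three properties.

**(c1)** The same recipe gives a class $c_x$ on the locus in $\mathcal H^I$ where the leg $x$ differs from the other legs. By excision, it is unchanged by modifications at those other legs.

**(c2)** On $\mathcal H_P$, the class $c$ for $G$ is the pullback of the class $c$ for $M$. Indeed, by the Whitney formula, $\mathrm{ch}_2(U)$ on the classifying stack of $P$ is pulled back from that of $M$.

**(c3)** Let $G=T$, and pass to a finite étale cover of $X$ that splits $T$. On the component where $\mathcal E_1=\mathcal E_0(\mu x)$,
$$c=\sum_{\chi}\langle\chi,\mu\rangle\,c_1(\mathcal E_0^\chi|_x),$$
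where $\chi$ runs over the weights of $U$ with multiplicity. Indeed, $\mathrm{ch}_2=\frac12\sum_\chi c_1(\mathcal E^\chi)^2$, and near $x'=x$ the modification adds $\langle\chi,\mu\rangle[\Delta]$ to $c_1(\mathcal E^\chi)$. The quadratic term is a multiple of $\Delta^*[\Delta]=0$.

Write $\mathcal S_{V_0\boxtimes V_0^*}$ as a convolution, and multiply by the class $c$ of the modification carrying $V_0$. This gives a map $\tilde c:\mathcal S_{V_0\boxtimes V_0^*}\to\mathcal S_{V_0\boxtimes V_0^*}(1)[2]$, which is multiplication by $c_x$ off the diagonal. Define
$$\xi_0:\ \mathcal S_{\hat{\mathfrak g}}\xrightarrow{\iota}\mathcal S_{V_0\otimes V_0^*}\xrightarrow{\Delta^*\tilde c}\mathcal S_{V_0\otimes V_0^*}(1)[2]\xrightarrow{\rm ev}\mathcal S_1(1)[2].$$

To normalize this map, define an endomorphism of $\hat{\mathfrak t}$ by
$$\Theta(t)=\sum_{\mu}\sum_{\chi}\langle t,\mu\rangle\langle\chi,\mu\rangle\,\chi ,$$
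where $\mu$ and $\chi$ run over the weights of $V_0$ and $U$ with multiplicity. It is the composite of two positive definite forms, so it is invertible. It commutes with $Q$ and with the Weyl group. Hence it extends uniquely to an ${}^LG$-automorphism of $\hat{\mathfrak g}$, whose restriction to $\hat{\mathfrak m}$ is the corresponding automorphism for $M$. Put
$$\xi=\xi^G=\xi_0\circ\Theta^{-1}.$$

**Lemma 2.3.**

1. *$\mathrm{CT}^0(\xi^G)$ is the pullback of $\xi^M$.*
2. *For $G=T$ and $t\in\hat{\mathfrak t}^Q$, we have $\xi(t)=c_1(\mathcal E^t|_x)$. This notation is extended linearly from the $E$-rational characters of $T$.*

*Proof.* Off the diagonal, $\mathrm{CT}(\tilde c^G)$ and $\tilde c^M$ agree, by (c2) and the projection formula. By Lemma 2.1 they have the same restriction to the diagonal. The maps $\iota$, $\mathrm{ev}$ and $\Theta$ are compatible with $\mathrm{CT}$ by (C). This proves (1).

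For (2), $\xi_0(t)$ is the trace of $t\cdot c$ on $V_0$. By (c3) this is $c_1(\mathcal E^{\Theta t}|_x)$. The identity can be checked on a finite étale cover, since $\Lambda$ has characteristic zero. $\square$

Let $V\in\operatorname{Rep}{}^LG$. We can convolve $\xi$, placed at $x$, with $\mathcal S_V$, placed at $y$, in two orders. This gives two maps
$$\xi^{\rm out},\ \xi^{\rm in}:\ \mathcal S_{\mathfrak g\boxtimes V}\to\mathcal S_{1\boxtimes V}(1)[2],$$
which induce $\xi_{T_V\mathcal F}$ and $T_V(\xi_{\mathcal F})$ respectively. The following is the key geometric statement.

**Proposition 2.4.** $\xi^{\rm out}-\xi^{\rm in}=\gamma(\mathrm{act})$.

*Proof.* Off the diagonal, the two orders of convolution give the same stack. The maps $\iota$, $\mathrm{ev}$ and $\Theta$ come from the local Hecke stack at $x$, and by (c1) the class $c$ does not see the modification at $y$. So the two maps agree there. By Lemma 2.1 their difference is $\gamma(f)$ for some $f$. By (B), over each component of $\mathrm{Bun}_G$, $f$ is an ${}^LG$-map $\mathfrak g\otimes V\to V$.

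The subspace $\hat{\mathfrak t}^Q$ generates $\mathfrak g$ as a representation. Indeed, it contains $\mathfrak g_2$ and the sum of the positive roots of $G$, which projects nontrivially to every simple factor. So it is enough to show that $f(t\otimes-)$ is the action of $t$, for $t\in\hat{\mathfrak t}^Q$. We check this after applying $\mathrm{CT}$ for the Borel. This functor is faithful on maps of Satake sheaves, and $\mathrm{Bun}_B$ meets every component of $\mathrm{Bun}_G$.

Let $\mathcal K$ be a kernel at $x$. In either order of convolution, stratify by the degree $d$ of the modification at $x$. This gives a finite filtration on $\mathrm{CT}(\mathcal K*\mathcal S_V)$, functorial in $\mathcal K$, with graded pieces $\mathrm{CT}^d(\mathcal K)*\mathrm{CT}(\mathcal S_V)$.

For $\mathcal K=\mathcal S_1$, the filtration is concentrated in degree $0$. For $\mathcal K=\mathcal S_{\mathfrak g}$, it is the filtration by the summands attached to the graded parts of $\mathfrak g$. This is clear off the diagonal, and restriction to that locus is fully faithful on Satake sheaves.

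It follows that, on the summand attached to $t\boxtimes V$, the maps $\mathrm{CT}(\xi^{\rm out})$ and $\mathrm{CT}(\xi^{\rm in})$ are computed on $\mathrm{gr}^0$. By Lemma 2.3 they are multiplication by $c_1(\mathcal E_1^t|_x)$ and $c_1(\mathcal E_0^t|_x)$, where $\mathcal E_0\dashrightarrow\mathcal E_1$ is the modification of $T$-bundles at $y$. If this modification has type $\mu$, the difference of the two classes is $\langle t,\mu\rangle[\Delta]$. Hence
$$[\Delta]\cup f(t\otimes-)=[\Delta]\cup t$$
on $\mathrm{CT}(\mathcal S_{1\boxtimes V})$. This sheaf is constant along $x$, and integrating over $x$ gives $f(t\otimes-)=t$. $\square$

### 2.4. The operator $z$

For $\mathcal F\in\mathcal D_J$, define
$$Z_{\mathcal F}=\xi_{\mathcal F}\circ u_{\mathcal F}:\ \mathcal F\to\mathcal F\boxtimes\Lambda(1)[2].$$
By the Künneth formula in the leg $x$, we can write
$$Z_{\mathcal F}=z_{\mathcal F}\otimes\eta_2+z'_{\mathcal F}\otimes\eta_1,\qquad z_{\mathcal F}\in\operatorname{End}(\mathcal F),\quad z'_{\mathcal F}\in\operatorname{Ext}^1(\mathcal F,\mathcal F).$$
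Both components are natural in $\mathcal F$. They commute with passing to the underlying object and with $-\boxtimes\tau$.

**Proposition 2.5.** *For $\mathcal F\in\mathcal D$ and $V\in\operatorname{Rep}{}^LG$, the following identities hold in $\mathcal D_{\{y\}}$:*
$$z_{T_V\mathcal F}-T_V(z_{\mathcal F})=L,\qquad z'_{T_V\mathcal F}-T_V(z'_{\mathcal F})=\pm\,\delta\cup L .$$

*Proof.* Put $u'=u_{T_V\mathcal F}=T_V(u_{\mathcal F})$. By Proposition 2.4 and Lemma 2.2,
$$Z_{T_V\mathcal F}-T_V(Z_{\mathcal F})=\gamma(\mathrm{act})\circ u'=\gamma(\mathrm{act}\circ\Delta^*u')=\gamma(L)=[\Delta]\cup L .$$
Now take Künneth components, using (1). $\square$

**Proposition 2.6.** *For every finite sheaf $\mathcal F$ on $\mathrm{Bun}_M$, we have $Z^G_{\mathrm{Eis}\,\mathcal F}=\mathrm{Eis}(Z^M_{\mathcal F})$.*

*Proof.* By base change, $T_{\mathcal K}\mathrm{Eis}\,\mathcal F$ is a $!$-pushforward from $\mathcal H_G^I\times_{\mathrm{Bun}_G}\mathrm{Bun}_P$. The stratification in (C) gives it a finite filtration, functorial in $\mathcal K$ and compatible with merging legs. By the projection formula, its $d$-th graded piece depends on $\mathcal K$ only through $\mathrm{CT}^d(\mathcal K)$.

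For $\mathcal K=\mathcal S_V$, this piece is $\mathrm{Eis}(T^M_{V_d}\mathcal F)$ up to a shift and Tate twists. So the filtration lies in $\mathcal D_I$, and each $L_i$ respects it. Since $L$ kills Tate twists, $L_i$ acts on the graded pieces by $\mathrm{Eis}(L_i)$.

Thus $Z^G=\xi^G\circ\mathrm{pr}\circ\Delta^*L_1\circ\mathrm{coev}$ is a composite of filtered maps. Its source and target have filtrations concentrated in degree $0$, so it equals the composite of the induced maps on $\mathrm{gr}^0$. By Lemmas 2.3 and 2.2(1), that composite is $\mathrm{Eis}$ applied to
$$\xi^M\circ\mathrm{pr}\circ e^M_{V_0}=\xi^M\circ u^M=Z^M.\qquad\square$$

### 2.5. The value of $z$ on the strata

We use the following observation twice.

**(T)** If $Z(\hat G)$ acts trivially on $V$, then the modifications in the support of $\mathcal S_V$ do not change the induced $G^{\rm ab}$-bundle. So $T_V$ commutes with tensoring by sheaves pulled back from $\mathrm{Bun}_{G^{\rm ab}}$. The same holds for transformations induced by maps between such kernels.

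**Lemma 2.7.** *Suppose the logarithm has type (s). Let $b$ be basic, let $\sigma$ be an irreducible supercuspidal representation of $J_b(E)$, and put $\mathcal F=i_{b!}\sigma$. Then $u_1=0$ on $\mathcal F$.*

*Proof.* Let $\phi$ be the Fargues–Scholze parameter of $\sigma$, and take $w$ of degree one. We will show that $\lambda$ kills every eigenvalue of $\phi(w)$ on $\mathfrak g_1$. By the spectral action [FS, X.1] and the Cayley–Hamilton theorem, these include all eigenvalues of $w$ on $T_{\mathfrak g_1}\mathcal F$. It will follow that $L=0$ on $T_{\mathfrak g_1}\mathcal F$, so $e_{\mathfrak g_1}=0$, and hence $u_1=0$ by Lemma 2.2(1).

Suppose that $\lambda$ does not kill all these eigenvalues. Since $\mathfrak g_1$ is self-dual, the number $n$ of eigenvalues with $\lambda>0$ is positive. On $V=\bigwedge^n\mathfrak g_1$, the largest value $a>0$ of $\lambda$ is taken by exactly one eigenvalue, counted with multiplicity. Let $\mathcal G$ be the summand of $T_V\mathcal F$ on which $L=a$, and let $\mathcal G_0$ be its underlying object.

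The sheaf $\mathcal F$ is killed by the maximal ideal $\mathfrak m_\phi$ of the spectral Bernstein center. On $\mathfrak m_\phi$-power torsion objects, the spectral action extends to the base change of the stack of parameters to the henselization at $\mathfrak m_\phi$. There the simple eigenvalue splits off a line bundle $\mathcal L$ from the tautological bundle $V$, and $\mathcal G_0=\mathcal L*\mathcal F$. Since $\mathcal L$ is invertible,
$$R\!\operatorname{Hom}(\mathcal G_0,\mathcal G_0)=R\!\operatorname{Hom}(\sigma,\sigma).$$
This complex lies in degrees $\geq0$ and has $H^0=\Lambda$. Hence $W$ acts on $H^0R\!\operatorname{Hom}(\mathcal G_0,\mathcal G)$ by a character $\tau$, and the evaluation map $\mathcal G_0\boxtimes\tau\to\mathcal G$ is an isomorphism. Therefore
$$\operatorname{Ext}^1(\mathcal G,\mathcal G)=\operatorname{Ext}^1(\mathcal G_0,\mathcal G_0)\oplus\Lambda\delta .$$

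The class $z'_{\mathcal G}=z'_{\mathcal G_0}\boxtimes\tau$ lies in the first summand. Every self-extension of the supercuspidal $\sigma$ is an infinitesimal unramified twist. So $z'_{\mathcal F}$ is cup product with a class pulled back from $H^1(\mathrm{Bun}_{G^{\rm ab}},\Lambda)$. By (T), $T_V(z'_{\mathcal F})$ is cup product with the same class, and its restriction to $\mathcal G$ also lies in the first summand.

By Proposition 2.5, the difference of these two classes is $\pm a\delta$. This contradicts $a\neq0$. $\square$

**Proposition 2.8.** *Let $b\in B(G)$, and let $A$ be a representation of $J_b(E)$ of finite length. Then*
$$z_{i_{b!}A}-\tfrac1s\operatorname{Log}\varpi_b$$
*is a semisimple endomorphism of $A$. It is zero if the logarithm has type (s).*

*Proof.* By Proposition 2.6 and (E), we may assume that $b$ is basic. By Bernstein's theory [Ren], $A$ is a quotient of a finite sum of representations parabolically induced from representations $\sigma\otimes\chi$ of Levi subgroups. Here $\sigma$ is irreducible supercuspidal and $\chi$ is finite-dimensional and unramified. Enlarging $\chi$ by induction from a subgroup of finite index, we may assume that it comes from the $E$-points of the cocenter of the Levi.

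The assertion passes to sums and quotients by naturality. Using Proposition 2.6 and (E) again, we reduce to $A=\sigma\otimes\chi$, with $\sigma$ supercuspidal for $J_b$ and $\chi$ a representation of $G^{\rm ab}(E)$. Write $z=z_1+z_2$ according to $u=u_1+u_2$.

The map $u_1$ is determined by $e_{\mathfrak g_1}$. Extend $\chi$ to a local system on $\mathrm{Bun}_{G^{\rm ab}}$. Then (T) shows that $z_1$ on $\sigma\otimes\chi$ equals $z_{1,\sigma}\otimes1$. This is a scalar by Schur's lemma, and it is zero in type (s) by Lemma 2.7.

It remains to compute $z_2$. The space $\mathfrak g_2$ has a basis $(\chi_i)$ of $E$-rational characters of $G$. Let $(\kappa_i)$ be the dual basis of rational cocharacters of the split center.

For an integral cocharacter $\kappa$ of the split center, viewed as a character of ${}^LG$, the functor $T_\kappa$ is translation by $\mathcal O(\kappa x)$. The group $W$ acts on $T_\kappa i_{b!}A$ through the central elements $\kappa(\mathrm{rec}\,w)$. Lemma 2.2(1) therefore gives
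$$u_2=\sum_i\chi_i\otimes\operatorname{Log}\kappa_i(\varpi),$$
where $\operatorname{Log}\kappa(\varpi)$ is extended linearly in $\kappa$.

The function $\int\xi(\chi_i)$ is locally constant on $\mathrm{Bun}_G$. Restricting to $\mathrm{Bun}_B$ and using Lemma 2.3 shows that it equals $\deg\mathcal E^{\chi_i}$. Since $b$ is basic, $\nu_b=\sum_i\deg(\mathcal E_b^{\chi_i})\,\kappa_i$. Hence $z_2=\frac1s\operatorname{Log}\varpi_b$. $\square$

**Theorem 2.9.** *For every logarithm there is a natural endomorphism $\zeta$ of the identity functor of $\mathcal D$ with the following properties.*

1. *$\zeta_{T_V\mathcal F}-T_V(\zeta_{\mathcal F})=L$ on the underlying object of $T_V\mathcal F$.*
2. *$\zeta_{\mathcal F}$ acts on $H^i(i_b^*\mathcal F)$ by $\frac1s\operatorname{Log}\varpi_b$, for all $b$ and $i$.*

*Proof.* In type (s), take $\zeta=z$. In type (u), let $\zeta_{\mathcal F}$ be the nilpotent part of $z_{\mathcal F}$ in the finite-dimensional algebra $\operatorname{End}(\mathcal F)$.

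The three operators in the first identity of Proposition 2.5 commute, by naturality, and in type (u) the operator $L$ is nilpotent. So (1) holds in both cases.

For $\mathcal F=i_{b!}A$ with $A$ in degree zero, (2) is Proposition 2.8. The general case follows from naturality with respect to the excision maps and the truncation maps. $\square$

### 2.6. Conclusion

We prove a form of the main theorem that is symmetric in the two bundles.

**Theorem 2.10.** *Let $b,b'\in B(G)$ and $V\in\operatorname{Rep}{}^LG$. Let $A$ be a finitely generated smooth representation of $J_{b'}(E)$, and let $w\in W$ with $\deg w\ne0$. Then*
$$\Phi=w^s\,(\varpi_b^{-1}\varpi_{b'})^{\deg w}$$
*is diagonalizable on $H=H^i(i_b^*T_Vi_{b'!}A)$, where $\varpi_{b'}$ acts through its action on $A$. It has finitely many eigenvalues, and they lie in $\Sigma$.*

*Proof.* Suppose first that $A$ has finite length. Theorem 2.9 gives
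$$\frac{\operatorname{Log}w}{\deg w}=\frac{\operatorname{Log}\varpi_b-\operatorname{Log}\varpi_{b'}}{s}$$
on $H$. The three elements commute, so $\operatorname{Log}\Phi=0$. This holds for every logarithm, which proves the theorem in this case.

In general $i_{b'!}A$ is compact, so $H$ is finitely generated over $J_b(E)$. It is therefore enough to treat $N=H^{K'}$ for a pro-$p$ open subgroup $K'\subset J_b(E)$. Let $\mathcal Z$ be the center of the finitely many Bernstein blocks meeting $A$. It is a finitely generated $\Lambda$-algebra.

By adjunction, $N=\operatorname{Ext}^i(\mathcal C,i_{b'!}A)$ for a compact object $\mathcal C$. Compact objects are generated by the sheaves $i_{b''\sharp}\,\text{c-Ind}_{K''}\Lambda$, where $i_{b''\sharp}$ is left adjoint to $i_{b''}^*$ [FS, VII.7]. For these, $R\!\operatorname{Hom}(-,i_{b'!}A)$ is $A^{K''}$ or zero. Hence $R\!\operatorname{Hom}(\mathcal C,i_{b'!}A)$ is bounded, with cohomology finitely generated over $\mathcal Z$.

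Let $\mathfrak m=(f_1,\dots,f_r)$ be a maximal ideal of $\mathcal Z$. The quotients $A_n=A/(f_1^n,\dots,f_r^n)A$ have finite length. By the Artin–Rees lemma, they form a pro-system isomorphic to that of the Koszul complexes of $A$ on $f_1^n,\dots,f_r^n$. A second application of Artin–Rees identifies the pro-systems
$$(N/\mathfrak m^kN)_k\qquad\text{and}\qquad(\operatorname{Ext}^i(\mathcal C,i_{b'!}A_n))_n .$$
So each $N/\mathfrak m^kN$ is a $\Phi$-equivariant subquotient of a group covered by the first case. Thus $\Phi$ is semisimple on it, with eigenvalues in $\Sigma$.

Now $R=\mathcal Z[\Phi]\subset\operatorname{End}(N)$ is a finitely generated commutative $\Lambda$-algebra. The value of $\Phi$ at a closed point of $\operatorname{Spec}R$ is an eigenvalue on some $N/\mathfrak mN$, so it lies in the countable set $\Sigma$. The set of these values is constructible and $\Lambda$ is uncountable, so it is a finite set $S$.

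The operator $\prod_{\alpha\in S}(\Phi-\alpha)$ kills every $N/\mathfrak m^kN$. Hence it kills $N$. $\square$

*Proof of Theorem 1.1.* By [FS, IX.3], $H^i_c(G,b,\mu)_K$ is a $J_b(E)\times W_{E_\mu}$-equivariant direct summand of $H^i(i_b^*T_Vi_{1!}\,\text{c-Ind}_K\Lambda)$. Here $V$ is the representation of ${}^LG$ induced from the highest weight representation attached to $\mu$. Apply Theorem 2.10 with $b'=1$. $\square$

## 3. Applications

We first treat the isotypic parts.

*Proof of Theorem 1.2.* With $V$ as above, $R\Gamma_c(G,b,\mu)[\rho]$ is, up to a shift and Tate twist, a direct summand of $i_1^*T_{V^*}i_{b!}\rho'$. Here $\rho'$ is the twist of $\rho$ by a character with values in $q^{\mathbb Z}$, which is trivial for basic $b$; see [FS, IX.3] and [HI]. The element $\varpi_b$ acts on $\rho'$ by a scalar, and $\varpi_1=1$. So Theorem 2.10 gives (1).

Similarly, $R\Gamma_c(G,b,\mu)[\pi]$ is a direct summand of $i_b^*T_Vi_{1!}\pi$. If $b$ is basic, then $\varpi_b$ lies in the center of $G(E)$. It acts on this complex through the central character of $\pi$, so Theorem 2.10 gives (2).

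If the central character has finite order, then in both cases the scalar by which $\varpi_b$ acts lies in $\Sigma$. This gives the last assertion. $\square$

**Corollary 3.1.** *Each cohomology group in Theorem 1.2, viewed as a Weil–Deligne representation, is Frobenius semisimple. Its underlying Weil representation is a finite sum $\bigoplus_\tau H_\tau\boxtimes\tau$, with $\tau$ irreducible and $H_\tau$ a representation of finite length of the remaining $p$-adic group.*

*Proof.* A smooth representation of the Weil group on which Frobenius is semisimple is itself semisimple. Take its isotypic decomposition. $\square$

In particular, the Weil representations that occur as subquotients in [Ham1, Theorem 1.2] occur as direct summands of the underlying Weil representation. We next remove the hypothesis on $G$.

**Corollary 3.2.** *Theorem 1.1 holds for every connected reductive group over $E$.*

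*Proof.* If $G$ has connected center, then $G=J_{b'}$ for a basic element $b'$ of its quasi-split inner form $G^*$, and $\mathrm{Bun}_G\cong\mathrm{Bun}_{G^*}$. This isomorphism shifts slopes by $\nu_{b'}$, so the claim is Theorem 2.10 for $G^*$.

In general, embed $G$ in a group $G'$ with connected center and the same derived group. At infinite level, $\mathrm{Sht}(G,b,\mu)$ is a fibre of the natural map from $\mathrm{Sht}(G',b,\mu)$ to $(G'/G)(E)$. So for $K'\subset G'(E)$ compact open, $\mathrm{Sht}(G,b,\mu)_{K'\cap G(E)}$ is open and closed in $\mathrm{Sht}(G',b,\mu)_{K'}$. This is compatible with $J_b(E)$ and with the Weil descent datum. The groups $K'\cap G(E)$ are cofinal among compact open subgroups of $G(E)$, and the claim follows. $\square$

Finally, we pass to quotients by lattices.

**Corollary 3.3.** *Let $b$ be basic and let $\Gamma\subset J_b(E)$ be a discrete cocompact subgroup. Then every $w\in W_{E_\mu}$ with $\deg w\ne0$ acts semisimply on*
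$$H^i_c(\Gamma\backslash\mathrm{Sht}(G,b,\mu)_K,\mathcal S_\mu),$$
*with eigenvalues in $\Sigma$.*

*Proof.* The representation $\rho=C^\infty(\Gamma\backslash J_b(E),\Lambda)$ is the pushforward of the constant sheaf along the proper map $[*/\Gamma]\to[*/J_b(E)]$. By base change, the group in question is a direct summand of $H^i(i_1^*T_{V^*}i_{b!}\rho)^K$.

Since $\rho$ is admissible, it is a direct sum of representations of finite length. The central element $\varpi_b$ has finite order on each of them, because it permutes each finite set $\Gamma\backslash J_b(E)/K'$. Now apply Theorem 2.10. $\square$

Under $p$-adic uniformization, as in [RZ, Chapter 6], the tube over the basic locus of a Shimura variety is a finite disjoint union of such quotients. Whenever this uniformization holds, Corollary 3.3 shows that Frobenius is semisimple on the compactly supported cohomology of the tube, at arbitrary level at $p$, with eigenvalues in $\Sigma$.
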